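\documentclass[oneside,10pt]{amsart}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tw}{\mathfrak{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sp}{Sp}
\numberwithin{equation}{section}

\begin{document}
\title[Invariant measures of exact regularity for NLS]{Invariant measures of exact Sobolev regularity for the energy-supercritical Schr\"odinger equations}
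\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing Schr\"odinger equation on $\T^d$, $d\ge2$, with an arbitrary power nonlinearity. For every $s>0$, including the orders below the scaling exponent, we build an invariant probability measure on $H^s$ whose data generate unique global solutions, bounded in $H^s$ for all time. The data are no smoother than $H^s$ in any direction, the measure vanishes on all sets of finite Hausdorff dimension, and the law of the mass can be prescribed. The proof is an infinite sequence of bifurcations at fixed mass and uses no external parameter.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Context}
This paper concerns the equation
\begin{equation}\label{NLS}
\partial_tu=i(\Delta u-|u|^{2q}u),\qquad u|_{t=0}=u_0\in H^s(\mathcal M),
\end{equation}
where $q>0$ and $\mathcal M$ is a compact Riemannian manifold of dimension $d$ without boundary. The main case is $\T^d=(\R/2\pi\Z)^d$. The scaling exponent is $s_{q,d}=\frac d2-\frac1q$. When $s_{q,d}>1$, neither mass nor energy controls a norm in which the equation can be solved locally. An invariant measure can then replace a conservation law. Our aim is to construct invariant measures carried by \emph{singular} data, meaning data of regularity $s\le\frac d2$ and no better.

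\subsection{Background and earlier results}
\subsubsection{Local theory and blow-up}
Strichartz estimates \cite{BGT,BD} give local solutions above a threshold which depends on the geometry and is at least $s_{q,d}$. In supercritical regimes, smooth solutions on $\R^d$ can blow up \cite{MRRS}. The preprint \cite{OAI} obtains an open set of blow-up data in a high Sobolev space on $\T^{12}$, for a large power. One therefore cannot expect, in general, an invariant measure of full support.

\subsubsection{Invariant tori}
Small smooth quasi-periodic solutions on $\T^d$ were constructed for integer $q$ by Wang \cite{Wang} and Procesi--Procesi \cite{PP}. P\"oschel \cite{Pos} introduced the idea of exciting infinitely many modes one after another. On the circle, Bernier--Gr\'ebert--Robert \cite{BGR} and Bernier--Procesi \cite{BP} carried this out without external parameters, with very rapidly decaying amplitudes. Non-smooth almost periodic solutions with sparse modes were found by Biasco--Massetti--Procesi \cite{BMP}. They work on the circle and use a convolution potential as a source of parameters.

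\subsection{Probabilistic approaches}
Globalization by an invariant measure goes back to Bourgain \cite{B94} for Gibbs measures. Fluctuation-dissipation measures for NLS were built by Kuksin--Shirikyan \cite{KS}. Sy \cite{Sy} combined the two methods to treat supercritical powers on $\T^3$ with $s>\frac32$, and Sy--Yu \cite{SY} reached lower orders on the ball.

The closest result to ours is the main theorem of Gueye, Longmou-Moffo and Sy \cite{GLS}. Let $d\ge3$, $s\le\frac d2$ and $\epsilon>0$. In the ranges tabulated below, they obtain an invariant measure on $H^s$ and a global flow on a set of full measure. The $H^{s-}$ norm grows at most like $(1+|t|)^\epsilon$, and the $L^2$ norm has an absolutely continuous law. More recently, Sy \cite{Sy26} bounded the $H^s$ norm itself by $(1+t)^{\frac12+}$ for the solutions of \cite{Sy}.

\subsection{The problem and the main result}
The theorem of \cite{GLS} says that the measure lives on $H^s$. It does not say that typical data fail to be smooth, or that they fill infinitely many dimensions. On the torus we obtain both properties, and we remove the restrictions on $q$ and $s$:
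\[
\begin{array}{|l||c|c|c|c|}
\hline
&\text{Power}&\text{Regularity}&\text{Bound in time}&\text{Data proved rough}\\ \hline
\text{\cite{GLS}, general}&q\ge1&s>s_{q,d}+\frac1{2q}&(1+|t|)^\epsilon\text{ in }H^{s-}&\text{no}\\ \hline
\text{\cite{GLS}, Zoll}&q\ge2&s>s_{q,d}&(1+|t|)^\epsilon\text{ in }H^{s-}&\text{no}\\ \hline
\text{\cite{GLS}, torus}&q\ge1+\frac2d&s>s_{q,d}&(1+|t|)^\epsilon\text{ in }H^{s-}&\text{no}\\ \hline
\text{Theorem \ref{main}}&q>0&s>0&\text{uniform in }H^s&\text{on }\T^d\\ \hline
\end{array}
\]

\begin{theorem}\label{main}
Let $d\ge2$, $q>0$, $s>0$, and let $\mathfrak m$ be a Borel probability measure on $(0,\infty)$. There exist a $\sigma$-compact set $\Sigma\subset H^s(\mathcal M)$ and a probability measure $\mu$ on $H^s(\mathcal M)$ with the following properties.
\begin{enumerate}
\item Each $u_0\in\Sigma$ generates a solution $\phi^tu_0\in C(\R;H^s)\cap L^\infty(\R\times\mathcal M)$ of \eqref{NLS}. It is unique in $C(I;L^2)\cap L^{2q}(I;L^\infty)$ for every compact interval $I\ni0$, and $\phi^t\Sigma=\Sigma$.
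\item $\sup_{t\in\R}\|\phi^tu_0\|_{H^s}\le4\|u_0\|_{H^s}$ for all $u_0\in\Sigma$.
\item $\mu(\Sigma)=1$.
\item Every $\phi^t$ preserves $\mu$.
\item The law of $\|u\|_{L^2}$ under $\mu$ is $\mathfrak m$.
\end{enumerate}
If $\mathcal M=\T^d$ and $A_0>0$ is given, we can require in addition:
\begin{enumerate}\setcounter{enumi}{5}
\item For all $u\in\Sigma$, $s'>s$ and $e\in\R^d\setminus\{0\}$, we have $\sum_\xi|e\cdot\xi|^{2s'}|\hat u(\xi)|^2=\infty$.
\item $\mu$ vanishes on every Borel subset of $H^s$ of finite Hausdorff dimension.
\item $\|u\|_{H^s}\ge A_0$ for all $u\in\Sigma$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{const}
Taken alone, (1)--(5) are elementary, and so are the corresponding conclusions of \cite{GLS} when there is no boundary. Indeed, a constant $z\neq0$ evolves into $ze^{-i|z|^{2q}t}$. It suffices to give $z$ a uniform phase and an independent modulus with the appropriate law. Uniqueness is checked in Section \ref{further}. This is all that we claim on a general manifold.

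The substance of the theorem is that (1)--(8) hold together on $\T^d$. By (6), no datum lies in $H^{s'}$ with $s'>s$, and none is a function of fewer than $d$ variables. If $s<s_{q,d}$, every solution has infinite critical norm at all times.
\end{remark}

\begin{remark}
Our solutions are quasi-periodic in time. They are large in $H^s$ but stay uniformly close to the circle of constants of the same mass. We do not describe the measures of \cite{GLS}; ours are built differently.

We add one mode at a time, as in \cite{Pos,BGR}. The Nash--Moser scheme relies on separation of singular sites \cite{CW,B98}, eigenvalue variation (see \cite{BB}), and Cartan's estimate for Schur complements \cite{B05}. Lemma \ref{pair} is a form of the T\"oplitz--Lipschitz idea of \cite{EK}. The additional difficulty here is that the mode $k$ must have amplitude about $|k|^{-s}$, which for small $s$ far exceeds the small divisors at that frequency. We overcome it by varying the travelling speed while the amplitude is frozen. The non-degeneracy of all the successive bifurcations is controlled by the recursion $\tw\mapsto\tw/(1-\tw)$ for a single number.
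\end{remark}

\subsection{Organization of the paper}
Section \ref{devices} reduces \eqref{NLS} to a lattice equation and gathers the linear tools. Section \ref{smooth} produces smooth solutions. Section \ref{insert} shows how to add a high frequency of prescribed $H^s$ size. The statistical ensemble and the measure are built in Section \ref{ensemble}.

\subsection{General notations}
Tori carry their normalized measure. We set $b=d+1$ and write $n=(\ell,\xi)$ and $v=(j,\eta)$ for points of $\Z\times\Z^d$. The symbol $|\cdot|$ is the maximum norm on $\Z^b$ and $\Z^{b+1}$, and the Euclidean norm otherwise. We put $\Omega_N=\{n\in\Z^b:0<|n|\le N\}$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

A function $w(\theta,y)$ on $\T\times\T^d$ is identified with its Fourier coefficients. We write $[w]=w_0$, $\check w_n=w_{-n}$ and $\langle w,w'\rangle=\sum w_nw_n'$, and $e_n$ is the unit sequence at $n$. The $\ell^1$ norm and its operator norm are denoted by $\|\cdot\|$, and the $\ell^2$ ones by $\|\cdot\|_2$. A \emph{weight} is a concave nondecreasing function $g$ on $[0,\infty)$ with $g(0)=0$. We set
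\[
\|w\|_g=\sum|w_n|e^{g(|n|)},\qquad\|w\|_{(s)}=\sum\langle\xi\rangle^s|w_n|,\qquad\mathsf d(n,n')=\min(|n-n'|,|n+n'|).
\]
For a matrix $L$, we write $L_E$ for its restriction to $E\times E$.

Exponents denoted by $C$ depend only on $d$. Other constants, and the meaning of ``large'', may also depend on $q$, $s$, the mass, a bound on the parameter $\lambda$ below and, in Section \ref{insert}, the data of Proposition \ref{add}.

\section{The reduced equation and deterministic devices}\label{devices}
We fix $\rho>0$ and work on $\T^d$ with solutions of $L^2$ norm $\rho$. This section provides:
\begin{enumerate}
\item a lattice equation for such solutions;
\item a separation property of its singular sites;
\item two lemmas for inverting its linearization.
\end{enumerate}

\subsection{The reduced equation}
Let $\lambda=(\omega,c)\in\R\times\R^d$. The function
\begin{equation}\label{ansatz}
u(t,x)=e^{-i\kappa t}U(-\omega t,x-ct)
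\end{equation}
solves \eqref{NLS} if
\begin{equation}\label{full}
(D_n(\lambda)-\kappa)U_n+(|U|^{2q}U)_n=0\quad(n\in\Z^b),\qquad D_n(\lambda)=|\xi|^2-\lambda\cdot n.
\end{equation}
We look for real coefficients, so that $\bar U=\check U$. For a small, possibly complex, sequence $w$ with $[w]=0$, set
\begin{gather*}
U=(\rho^2-\langle w,w\rangle)^{1/2}+w,\qquad\Psi(w)=\frac{[(U\check U)^{q+1}]}{2q+2},\qquad\kappa(w)=\frac{[U^{q+1}\check U^q]}{[U]},\\
G(w)=\nabla\Psi(w)=U^{q+1}\check U^q-\kappa U,\qquad V=(q+1)(U\check U)^q-\kappa,\qquad\nu(w)=[V],\qquad\beta=\nabla\nu.
\end{gather*}
Note that $[G]=0$. Every real solution of
\begin{equation}\label{red}
F(\lambda,w):=D(\lambda)w+G(w)=0
\end{equation}
gives a solution of \eqref{full} with $\|U\|_2=\rho$. The linearization $L=D+G'(w)$ is symmetric.

These definitions make sense with any number of angles. With an additional angle $\varphi$, put
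\[
\bar\Psi(w,J)=\Psi(w+\sqrt Je^{i\varphi}),\quad\bar\nu(w,J)=\nu(w+\sqrt Je^{i\varphi}),\quad\Gamma_1=4\bar\Psi_{JJ}(w,0),\quad\Gamma_2=2\bar\nu_J(w,0).
\]
To compute these, let $u_T=(\rho^2-\langle w,w\rangle-T)^{1/2}+w$, $I_x(T)=[(u_T\check u_T)^x]$, and
\[
\cH(w,T)=I_{q+1}(T)+(q+1)^2TI_q(T)+\tfrac12q^2(q+1)^2T^2I_{q-1}(T).
\]
By the binomial series, up to terms of third order in $(J,J')$,
\[
(2q+2)\Psi(w+\sqrt Je^{i\varphi}+\sqrt{J'}e^{i\varphi'})=\cH(w,J+J')-\tfrac14q^2(q+1)^2(J^2+J'^2)I_{q-1}(0).
\]
Hence, at $T=0$,
\begin{equation}\label{Gam}
\nu=2\bar\Psi_J(w,0)=\frac{\cH_T}{q+1},\qquad\Gamma_2=\frac{2\cH_{TT}}{q+1},\qquad\Gamma_2-\Gamma_1=q^2(q+1)I_{q-1}.
\end{equation}
When $L_\Omega$ is invertible, we define the \emph{twist} $\tw$ on $\Omega$ by
\[
\chi_\Omega=\langle L_\Omega^{-1}1_\Omega\beta,\beta\rangle,\qquad\tw=\frac{\Gamma_2-\chi_\Omega}{\Gamma_2-\Gamma_1}.
\]
It will have to avoid the countable compact set $\mathcal Z=\{0,1,\frac12,\frac13,\dots\}$. The complement of $\mathcal Z$ is stable under $\tw\mapsto\tw/(1-\tw)$, since this map subtracts $1$ from $1/\tw$.

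\begin{lemma}\label{alg}
There are $r>0$ and $C_0\ge1$, depending only on $q$ and $\rho$, such that for any weight $g$ the maps $G,V,\beta,\kappa,\Gamma_1,\Gamma_2$ and $(\Gamma_2-\Gamma_1)^{-1}$ are holomorphic and bounded by $C_0$ on $\{\|w\|_g<20r\}$. Sequences are measured here in $\|\cdot\|_g$. On this ball,
\begin{gather}
G'(w)_{nn'}=V_{n-n'}+V^1_{n+n'}+w_ny_{n'}+y_nw_{n'},\qquad\|V^1\|_g+\|y\|_g\le C_0,\label{struct}\\
\sup_{n'}\sum_n|G'(w)_{nn'}|e^{g(\mathsf d(n,n'))}\le C_0.\label{decay}
\end{gather}
The same holds if $|n|$ is replaced by any even subadditive length.
\end{lemma}
\begin{proof}
The norm $\|\cdot\|_g$ is an algebra norm, so the bounds follow from the binomial series around $U=\rho$ and from \eqref{Gam}. Differentiating $G$ gives \eqref{struct} with $V^1=qU^{q+1}\check U^{q-1}$ and $y=-(V+V^1)/[U]+[V+V^1]w/(2[U]^2)$. This implies \eqref{decay}, after enlarging $C_0$.
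\end{proof}

\subsection{Separation of the singular sites}
Let $\Theta=100C_0$. We always assume $\operatorname{Re}\omega>\omega_0$, where $\omega_0\ge10\Theta$ is a large constant depending on $q$ and $\rho$. For real $\lambda$, a site $n$ is \emph{singular} if $|D_n(\lambda)|\le\Theta$. Everything in this section also holds with the threshold $2\Theta$. Each $\xi$ carries at most one singular site, and
\begin{equation}\label{parab}
\ell=|n|\le|\xi|^2\quad\text{if $n$ is singular and $|n|$ is large.}
\end{equation}

We call $k\in\Z^d$ \emph{generic of size $K$} if $K/2\le|k|\le2K$ and
\[
|k\cdot\eta|\ge K^{1/2}\quad\text{for all }\eta\in\Z^d\text{ with }0<|\eta|\le K^{1/(3d)}.
\]
Only $O(K^{d-1/6})$ vectors of this size are not generic. Given $n_*=(\ell_*,k)$, define
\[
\pi(v,m)=v+mn_*\quad(v\in\Z^b,\ m\in\Z),\qquad|n|_*=\min\{|x|:\pi(x)=n\}.
\]
Let $\mathsf d_*$ be the corresponding version of $\mathsf d$.

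\begin{lemma}\label{chains}
Let $k$ be generic of size $K$, and let $X,Y$ be large.
\begin{enumerate}
\item If $Y^C\le K$, then for each $n_0$ the singular sites $n_0+\pi(v,m)$ with $|(v,m)|\le Y$ involve at most $d+2$ values of $m$.
\item There is $C_*=C_*(d)\ge2$ with the following property. If a chain has steps $\mathsf d\le4X$ and all its points but at most one are singular, then its ends satisfy $\mathsf d\le\frac12X^{C_*}$. The same holds for $\mathsf d_*$ if $X^C\le K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After doubling $Y$, we may assume that $n_0$ is singular. For another singular site we then have
\[
\bigl(2\xi_0\cdot(mk+\eta)-m\lambda\cdot n_*\bigr)+m^2|k|^2+2mk\cdot\eta=O(Y^2).
\]
The bracket is linear in $x=(m,\eta)\in\Z^{d+1}$. Suppose that $d+2$ such sites have distinct nonzero $m_i$. Choose a minimal linear relation $\sum c_ix_i=0$ among them, with nonzero integers $c_i=O(Y^{d+1})$. Then
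\[
|k|^2\sum c_im_i^2+2k\cdot\sum c_im_i\eta_i=O(Y^{d+3}).
\]
The first sum must vanish, and then the second one vanishes by genericity. So $\sum c_im_ix_i=0$. This relation is not proportional to the first, which contradicts minimality.

(2) We use Bourgain's lemma \cite{B98,B05}, in the form given in \cite[\S2.1]{BM}: a sequence of distinct $\xi_i\in\Z^d$ with $|\xi_{i+1}-\xi_i|+\bigl||\xi_{i+1}|^2-|\xi_i|^2\bigr|\le Z$, where $Z\ge2$, has at most $Z^C$ terms.

Call a set \emph{thin} if, for large $Z$, its chains of distinct points with steps at most $Z$ have at most $Z^C$ points. By Bourgain's lemma, the singular set $\cS$ is thin. The union of two thin sets is thin, with a larger exponent. Indeed, the runs of a chain in the first set have at most $Z^C$ points, so the remaining points form a chain in the second set with steps at most $2Z^{C+1}$.

Now take a shortest chain between the two ends and cut it at the exceptional point. After changes of sign, each piece is a chain of distinct points of $\cS\cup(-\cS)$ with steps of length at most $4X$. This proves the claim for $\mathsf d$.

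For $\mathsf d_*$, lift the first $X^{C_*-2}$ points of a piece, if there are that many, to a chain in $\Z^{b+1}$ with steps at most $4X$. By (1), the lift lies in $2(d+2)$ translates of $\pm\cS\times\{0\}$. This union is thin with an exponent depending only on $d$, a contradiction if $C_*$ is large.
\end{proof}

\subsection{Two inversion lemmas}
Let $\Omega\subset\Z^b\setminus\{0\}$ be finite and $\|w\|_g\le10r$. Let $\cS\subset\Omega$ be the set of singular sites for some parameter, and assume that $|D_n(\lambda)|\ge\Theta/2$ on $\Omega\setminus\cS$. Since $\|G'\|_2\le C_0$,
\begin{equation}\label{conc}
\|L_\Omega h\|_2\le2\|h\|_2\quad\Longrightarrow\quad\|1_{\Omega\setminus\cS}h\|_2^2\le\tfrac1{10}\|h\|_2^2.
\end{equation}
Split $\cS$ into classes connected by steps $\mathsf d\le4X$. The $2X$-neighbourhood in $\Omega$ of a class is called an \emph{$X$-block}. The blocks are disjoint, and they have diameter at most $X^{C_*}$ by Lemma \ref{chains}. The next lemma holds for both lengths $|\cdot|$ and $|\cdot|_*$, with $X$ as in Lemma \ref{chains}.

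\begin{lemma}[Localization lemma]\label{loc}\leavevmode
\begin{enumerate}
\item If $h\ne0$ and $\|L_\Omega h\|\le\eps\|h\|$ with $e^{-g(X)}\le\eps\le\frac14$, then some block $E$ satisfies $1_Eh\ne0$ and $\|L_\Omega1_Eh\|\le C\eps\,\#\Omega\,\|1_Eh\|$.
\item If $\|L_\Omega^{-1}\|\le N$, then $\sum_{n:\,\mathsf d(n,n')>X^{C_*}}|(L_\Omega^{-1})_{nn'}|\le CN^2e^{-g(X)}$ for every $n'$.
\item Suppose that $\Omega\subset\Omega'$, that $\Omega$ contains all nonzero sites of length at most $3X^{C_*}$, and that both inverses are bounded by $N\ge1$. Then $|\chi_\Omega-\chi_{\Omega'}|\le CN^3e^{-g(X)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N=\Omega\setminus\cS$. By a Neumann series, $L_{\mathcal N}^{-1}$ satisfies \eqref{decay} with the bound $1/C_0$. Moreover $1_{\mathcal N}h=L_{\mathcal N}^{-1}1_{\mathcal N}(L_\Omega h-G'1_\cS h)$. Hence the part $h''$ of $h$ at distance more than $X$ from $\cS$ obeys
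\[
\|h''\|\le\|1_{\mathcal N}L_\Omega h\|+e^{-g(X)}\|h\|.
\]
For a block $E$, the vector $[L_\Omega,1_E](h-h'')$ involves only entries of $G'$ at distance more than $X$. Therefore
\begin{equation}\label{comm}
\|[L_\Omega,1_E]h\|\le C\|1_{\mathcal N}L_\Omega h\|+Ce^{-g(X)}\|h\|.
\end{equation}
In (1) we have $\|h''\|\le\|h\|/2$. So some block has $\|1_Eh\|\ge\|h\|/(2\#\Omega)$, and \eqref{comm} gives the claim.

For (2), add $n'$ to $\cS$, let $E$ be its block, and take $h=L_\Omega^{-1}e_{n'}$. Then $L_\Omega1_{\Omega\setminus E}h=-[L_\Omega,1_E]h$, and we apply \eqref{comm}.

For (3), let $z=L_\Omega^{-1}1_\Omega\beta$. By (2) and the decay of $\beta$, the part of $z$ beyond length $2X^{C_*}$ is $O(N^2e^{-g(X)})$. So $L_{\Omega'}z-1_{\Omega'}\beta=1_{\Omega'\setminus\Omega}(G'z-\beta)$ obeys the same bound. It remains to apply $L_{\Omega'}^{-1}$.
\end{proof}

\begin{lemma}\label{cartan}
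Let $\mathcal A(t)$ be a holomorphic matrix on $|t|\le12\varrho$. Assume that $\mathcal A(0)$ is real symmetric with at most $\mathsf n$ eigenvalues in $[-\delta,\delta]$, where $\mathsf n\ge1$, and that
\[
\|\mathcal A(t)-\mathcal A(0)\|_2\le\delta/2,\qquad\|\mathcal A(i\varrho)^{-1}\|_2\le T/\delta,\qquad T\ge2.
\]
Then for $0<\eps<\frac12$ we have $\|\mathcal A(t)^{-1}\|_2\le\delta^{-1}\eps^{-C\mathsf n\log T}$ on $[-\varrho,\varrho]$, outside a set of measure $\eps\varrho$.
\end{lemma}
\begin{proof}
On the orthogonal complement of the corresponding eigenvectors, the compression of $\mathcal A(t)$ has an inverse bounded by $2/\delta$. Let $2\delta S(t)$ be the Schur complement. Then $\|S\|_2\le1$, $|\det S(i\varrho)|\ge(2T)^{-\mathsf n}$, and $\|\mathcal A^{-1}\|_2\le C/(\delta|\det S|)$.

Cartan's estimate \cite[Lecture 11]{Lev} reads as follows. If $f$ is holomorphic with $|f|\le1$ on $|t-t_0|\le2eR$, then $|f|\ge|f(t_0)|^{C\log(1/\eps)}$ on $|t-t_0|\le R$, outside discs with radii of sum at most $\eps R/4$. We apply it to $f=\det S$, with $t_0=i\varrho$ and $R=2\varrho$.
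\end{proof}

\section{Construction of smooth solutions}\label{smooth}
We first set up a Nash--Moser iteration, and then provide its starting point. Let $\tau=6C_*$ and $\gamma=1/\tau$.

\subsection{The iteration}
\begin{definition}
An \emph{$(M,N,\eps)$-family} with real centre $\lambda_0$ is a holomorphic map $w(\lambda)$ on $|\lambda-\lambda_0|<1/N$, real for real $\lambda$ and supported in $\Omega_M$, such that
\[
\|w\|\le r-\tfrac1M,\qquad\|\partial_\lambda w\|\le M,\qquad\|F(\lambda,w(\lambda))\|\le\eps,\qquad\|L_{\Omega_{M^\tau}}(\lambda_0)^{-1}\|\le N.
\]
Its twist is the twist on $\Omega_{M^\tau}$ at $\lambda_0$.
\end{definition}

\begin{lemma}[Iteration lemma]\label{step}
There is $p=p(d)\ge2\tau$ with the following property. Let $w$ be an $(M,N,\eps)$-family with $M$ large, and suppose that
\[
\max(M^\tau,N)\le M'\le e^M,\qquad\log(1/\eps)\ge(\log M')^2.
\]
Then there is an $(M',M'^p,e^{-M'^\gamma})$-family $w'$, with centre within $M'^{-2\tau}$ of $\lambda_0$, such that
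\[
\|w'-w\|+\|\partial_\lambda(w'-w)\|\le\eps^{1/3},\qquad|\tw'-\tw|\le1/M.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the new centre.} Let $N'=M'^\tau$ and $\Omega=\Omega_{N'}$. We let $\omega$ vary by at most $N'^{-2}$, with $c$ fixed. Then $L_\Omega$ changes by $O(1/N')$, so the inverse on $\Omega_{M^\tau}$ stays bounded by $2N$. We use the singular sites of $\lambda_0$, the weight $g(x)=x/M$, and $X=M^3$. The blocks have diameter at most $M^{\tau/2}$.

Let $E$ be a block not contained in $\Omega_{M^\tau}$. By \eqref{parab}, there is $\ell_0\ge M^\tau/2$ such that $\bigl||\ell|-\ell_0\bigr|\le M^{\tau/2}$ on $E$, and $\ell>0$ at the singular sites of $E$. Now $\partial_\omega L_E=-\diag(\ell)+O(M)$. By \eqref{conc}, each analytic eigenvalue branch of $L_E$ has derivative at most $-1$ whenever it lies in $[-1,1]$.

There are $O(N'^b)$ branches in all. Hence at some point $\lambda_1$ of our segment they all have modulus at least $N'^{-b-3}$. For the blocks inside $\Omega_{M^\tau}$ we have the bound $2N$. Since $e^{-g(X)}=e^{-M^2}$ and $N'\le e^{\tau M}$, Lemma \ref{loc}(1) gives $\|L_\Omega(\lambda_1)^{-1}\|\le N'^C$.

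\emph{Step 2: the correction.} Let $g'(x)=\min(xM'^{-1/2},2M'^\gamma)$. Apply Lemma \ref{loc}(2) with $X=M'^{3\gamma}$, for which $X^{C_*}=M'^{1/2}$ and $g(X)\ge M'^{2\gamma}$. It shows that $L_\Omega(\lambda_1)^{-1}$ is bounded by $N'^C$ for the norm $\|\cdot\|_{g'}$. If $p$ is large, this persists for complex $|\lambda-\lambda_1|\le2M'^{-p}$.

Since $\|F\|_g\le CM^2$ and $g'\le g/2$, the Cauchy--Schwarz inequality gives $\|F\|_{g'}\le CM\eps^{1/2}$. The contraction principle then yields a holomorphic $h(\lambda)$ supported in $\Omega$, real for real $\lambda$, with
\[
1_\Omega F(\lambda,w+h)=0,\qquad\|h\|_{g'}\le N'^C\eps^{1/2}.
\]
Set $w'=w+1_{\Omega_{M'}}h$. As $g'=2M'^\gamma$ beyond $M'$, we get $\|F(\lambda,w')\|\le CN'^2e^{-2M'^\gamma}\le e^{-M'^\gamma}$. Cauchy's inequality bounds $\partial_\lambda h$.

\emph{Step 3: the twist.} Moving from $\lambda_0$ to $\lambda_1$ changes $\tw$ by $O(N^2/N')$. Passing from $\Omega_{M^\tau}$ to $\Omega$ changes it by $O(N'^Ce^{-M^2})$, by Lemma \ref{loc}(3). Replacing $w$ by $w'$ changes it by $O(N'^C\eps^{1/3})$, and at most doubles the norm of the inverse.
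\end{proof}

We iterate the lemma with $M_1=M'$ and $M_{j+1}=M_j^p$. This gives $(M_j,M_j^p,e^{-M_j^\gamma})$-families $w_j$ on nested balls shrinking to a point $\lambda_\infty$, with
\begin{equation}\label{incr}
\|w_{j+1}-w_j\|+\|\partial_\lambda(w_{j+1}-w_j)\|\le e^{-M_j^\gamma/3}.
\end{equation}
So $w_j(\lambda_\infty)$ converges to a smooth solution $w_\infty$ of \eqref{red}, with $\|w_\infty\|\le r$, and the twists have a limit $\tw_\infty$. For large $M$,
\begin{equation}\label{limit}
|\lambda_\infty-\lambda_0|\le1/M',\qquad\|w_\infty-w(\lambda_\infty)\|_{(s)}\le1/M,\qquad|\tw_\infty-\tw|\le2/M.
\end{equation}
A solution $(\lambda_\infty,w_\infty)$ obtained in this way is called \emph{regular} if $\tw_\infty\notin\mathcal Z$.

\subsection{A first regular solution}
The constant $w=0$ is not always suitable: for $q=2$ its twist is $\frac13$. We start instead from a travelling wave.

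\begin{proposition}\label{start}
For all $q,\rho>0$ there is a regular solution.
\end{proposition}

The proof needs a computation. Write $\cH(J,T)=\cH(\sqrt Je^{i\varphi},T)$ and set, at $T=0$,
\[
\tw(J)=\frac{2(\cH_{TT}-\cH_{JT}^2/\cH_{JJ})}{q^2(q+1)^2I_{q-1}}.
\]
\begin{lemma}\label{comp}
There are arbitrarily small $J>0$ with $\cH_{JJ}(J,0)\ne0$ and $\tw(J)\notin\mathcal Z$.
\end{lemma}
\begin{proof}
By homogeneity we take $\rho=1$. Then $I_x=[|\sqrt{1-J-T}+\sqrt Je^{i\varphi}|^{2x}]$, which is symmetric under $J\mapsto1-J-T$. The function $\cH(J,0)$ is analytic on $[0,\frac12)$ and $C^1$ up to $\frac12$. Its slope is $q(q+1)$ at $0$ and vanishes at $\frac12$. So $\cH_{JJ}\not\equiv0$, and $\tw$ is meromorphic near $[0,\frac12)$. As $\mathcal Z$ is countable, it suffices to show that $\tw$ is not a constant belonging to $[0,1]$.

Suppose that it is. At $J=0$,
\[
\cH_{TT}=\cH_{JT}=q(q+1)(q^2-q-1),\qquad\cH_{JJ}=\tfrac12q(q+1)(q^2-3q-2).
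\]
So $\tw(0)=2(q^2-q-1)/(2+3q-q^2)$, with a pole if the denominator vanishes. The condition $0\le\tw(0)\le1$ forces $1.6<q<2.26$.

For these $q$, the derivatives in $\tw$ are continuous up to $J=\frac12$. There $\cH_{JJ}=-4(q+1)[(1+\cos\varphi)^q\cos\varphi]<0$. By symmetry, $\cH_{JT}=\frac12\cH_{JJ}$ at this point, and so
\[
\cH_{TT}-\frac{\cH_{JT}^2}{\cH_{JJ}}=\frac{d^2}{dT^2}\cH\Bigl(\frac{1-T}2,T\Bigr)\Big|_{T=0}=q(q+1)c_{q+1}-2q(q+1)^2c_q+q^2(q+1)^2c_{q-1}.
\]
Here $c_x=[(1+\cos\varphi)^x]$, which satisfies $c_x=\frac{2x-1}xc_{x-1}$. The right side therefore equals $c_{q-1}\bigl(q^2(q^2-2q-1)+1\bigr)$. This is negative, because $q^2>2.56$ and $q^2-2q-1<-0.41$. Thus $\tw(\frac12)<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{start}]
Fix a small $J$ as in Lemma \ref{comp}, and let $\sigma_0=-2\bar\Psi_J(0,J)$. Take $n_1=(0,k)$ with $k$ primitive and large, and look for $w$ supported in $\Z n_1$. With $\sigma=D_{n_1}(\lambda)$ we have $D_{mn_1}=m\sigma+(m^2-m)|k|^2$.

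Divide the equations with $m\ne1$ by $D_{mn_1}$. For $|k|=\infty$ and $\sigma=\sigma_0$, the resulting system has the solution $\sqrt Je_{n_1}$. It is non-degenerate, since the remaining diagonal entry is $4J\bar\Psi_{JJ}\ne0$. For large $k$, the implicit function theorem gives exact solutions $w(\sigma)$, holomorphic near $\sigma_0$, with $\sum|w_{mn_1}|e^{|m|}\le r/2$. We truncate them to $\Omega_M$ and set $N=M^\tau$. The residual is exponentially small in $M$.

The matrix $L_{\Omega_N}$ splits over the sets $\pm(n+\Z n_1)$. On $\Z n_1$, at $\sigma=\sigma_0$, its inverse is bounded uniformly in $M$. Also $\beta$ is supported there, and $\chi=\bar\nu_J^2/\bar\Psi_{JJ}+o(1)$ as $k\to\infty$. By \eqref{Gam}, the twist is $\tw(J)+o(1)$. We fix $k$ so that it stays away from $\mathcal Z$ for large $M$.

Now let $\lambda$ range over a unit ball of the hyperplane $\sigma=\sigma_0$, centred at a point with $\omega=2\omega_0$. This does not change $w$. For $n\notin\Z n_1$, the restriction of $L_{\Omega_N}$ to $\pm(n+\Z n_1)$ has the form $\mathcal A-t\mathcal J$. Here $t=\lambda\cdot n$, and $\mathcal J=\pm1$ on the two progressions. The gradient of $t$ along the hyperplane has length at least $1/|k|$.

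On each progression, $D$ is quadratic with leading coefficient $|k|^2>2\Theta$, so there are at most two singular sites. Hence Lemma \ref{cartan} applies around any real $t$, with $\mathsf n=4$, $\delta=50C_0$, $\varrho=2C_0$ and $T=50$. Taking $\eps=N^{-b-1}$ and summing over $n$, we find $\lambda$ with $\|L_{\Omega_N}^{-1}\|\le N^C$. We conclude by Lemma \ref{step}, with $M'$ a power of $M$, and by \eqref{limit}.
\end{proof}

\section{Adding a high frequency}\label{insert}
The following proposition is the heart of the paper.

\begin{proposition}\label{add}
Let $(\lambda_\infty,w_\infty)$ be regular, let $A>0$, and let $e\in\R^d$ be a unit vector. There is a sequence of regular solutions $(\lambda',w')$ and of sites $n_*=(\ell_*,k)$ along which $|k|\to\infty$, $k/|k|\to e$, $\lambda'\to\lambda_\infty$, $\|w'-w_\infty\|\to0$, and
\[
\|w'-w_\infty-A\langle k\rangle^{-s}e_{n_*}\|_{(s)}\le A/8.
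\]
\end{proposition}

Throughout the section $M=M_j$ is one of the scales that define $w_\infty$, and $j\to\infty$. There are three steps.
\begin{itemize}
\item We move $\lambda$ so that resonances of the old solution are isolated.
\item We build an approximate solution containing the new mode.
\item We invert its linearization by varying $c$ at fixed amplitude.
\end{itemize}

\subsection{Isolation of the resonances}
Let $H=D+(V_{n-n'})$ be the T\"oplitz part of $L$, computed at $w_j(\lambda)$. On a translate $n+Q$ of a rectangle $Q\subset[-2P,2P]^b$, it equals
\begin{equation}\label{transl}
|\xi|^2-\lambda\cdot n+\diag(2\xi\cdot\eta)+H_Q.
\end{equation}
Let $\Sp(\lambda)$ be the set of all eigenvalues of the matrices $\diag(2\xi\cdot\eta)+H_Q$, over all $\xi\in\Z^d$ and all such $Q$, together with their integer translates.

\begin{lemma}\label{pair}
There is $B=B(d)\ge3b+6+2p$ such that the following holds with $\delta=M^{-B}$. If $\log M\le P\le M^{1/3}$, then some real $\lambda$ within $M^{-4p}$ of the centre of $w_j$ satisfies
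\begin{equation}\label{mel}
\dist\bigl(\lambda\cdot v,\Sp(\lambda)-\Sp(\lambda)\bigr)\ge\delta\qquad\text{for }P^2\le|v|\le2M.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z_i=M^{B_0^i}$ for $1\le i\le2d+2$, with $B_0=B_0(d)$ large. Let $E_i(\xi)$ be the span of the integer vectors $\eta\in[-4P,4P]^d$ with $|2\xi\cdot\eta|\le Z_i$. For any $\xi,\xi'$, a dimension count gives $i\le2d+1$ such that $E_i=E_{i+1}$ for both of them.

For this $i$, split $Q$ according to the class of $\eta$ modulo $E_i(\xi)$. The values of $2\xi\cdot\eta$ on different classes differ by more than $Z_{i+1}$, while $\|H_Q\|_2\le M$. So each unit eigenvector lies in one class, up to $O(M/Z_{i+1})$. Its eigenvalue is then within $O(M^2/Z_{i+1})$ of an eigenvalue of the restriction to that class.

Up to an integer multiple of the identity, this restriction is determined by $Q$, the class, a basis of $E_i(\xi)$ chosen among the generators, and the values of $2\xi\cdot\eta$ on that basis. Modulo integers, its ordered eigenvalues therefore belong to a list of at most $Z_i^{d+1}$ functions of $\lambda$. These functions are $CP$-Lipschitz, because $\partial_\lambda w_j$ is bounded uniformly in $j$ by \eqref{incr}.

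For two functions $f,f'$ of the list and $|v|\ge P^2$, the function $\lambda\cdot v-f+f'$ has slope between $1$ and $CM$ in the direction of $v$. It is therefore within $Z_{i+1}^{-1/2}$ of $\Z$ on a proportion at most $M^CZ_{i+1}^{-1/2}$ of the ball. The sum of these proportions over $v,f,f',i$ tends to zero if $B_0$ is large. Any remaining $\lambda$ satisfies \eqref{mel} for every $\delta\le1/Z_{2d+2}$.
\end{proof}

We recentre $w_j$ at this point. It becomes an $(M,2M^p,e^{-M^\gamma})$-family, and its twist changes by $o(1)$. We then apply Lemma \ref{step} with $M'=1/\delta$. Call the resulting family $w^0$, its centre $\lambda^0$, and its linearization $L^0$. Put $R=\delta^{-\tau}$. From now on $H$ and $\Sp$ refer to $w^0$. For real $|\lambda-\lambda^0|<\delta^p$, the left side of \eqref{mel} still exceeds $\delta/2$.

By \eqref{incr} and the bounds on the supports, $\|w^0\|_g\le2r$ for a weight $g(x)=\epsilon_0x^\alpha$. Here $\alpha=\alpha(d)>0$, and $\epsilon_0\in(0,\frac12)$ does not depend on $j$. In particular $\|w^0-w_\infty\|_{(s)}\to0$.

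We decrease $\alpha$ by a factor larger than $C_*$, and so that $\alpha\tau<\gamma$. By Lemma \ref{loc}(2), $(L^0_{\Omega_R})^{-1}$ is then bounded by $M^C$ for both $\|\cdot\|$ and $\|\cdot\|_g$, on a complex ball of radius $M^{-C}$ around $\lambda^0$. We take this ball so small that the twist on $\Omega_R$ is $\tw_\infty+o(1)$ on it. Neither $B$ nor $\alpha$ depends on $P$, so we may now choose
\[
\vartheta=\frac\alpha{5C_*},\qquad P=M^{\vartheta/(3b)},\qquad X=M^{1/C_*}.
\]
A quantity is \emph{negligible} if it is $o(\exp(-M^{4\vartheta}))$. Examples are $e^{-g(X)}$ and $\|1_{\Omega_R}F(\lambda,w^0)\|_g$, multiplied by any power of $M$.

Finally let $K=M^{B'}$. Choose $k$ generic of size $K$ with $|k-Ke|\le K/\log K$, and set
\[
J_0=A^2\langle k\rangle^{-2s},\qquad\epsilon_1=\sqrt{J_0}+K^{-1/2}.
\]
The exponent $B'=B'(d,s)$ is so large that $R^sM^C\epsilon_1\to0$ for each of the finitely many exponents $C$ below.

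\subsection{The approximate solution}
For $n_*=(\ell_*,k)$ and $\sigma=D_{n_*}(\lambda)$, the divisor at $\pi(v,m)$ is
\[
\hat D_{(v,m)}=D_v(\lambda)+m\sigma+(m^2-m)|k|^2+2mk\cdot\eta.
\]
We first treat $\sigma$ as an unknown. We work on $\Z^{b+1}$, where $m$ is dual to a new angle $\varphi$, and consider
\begin{equation}\label{lift}
\hat DW+G(W)=0\quad\text{on }\hat\Omega=\{0<|(v,m)|\le R\}.
\end{equation}
Let $\hat L$ be its linearization on $\hat\Omega$. We identify $\Z^b$ with $\{m=0\}$, and write $\pi_*$ for the push-forward of sequences by $\pi$.

\begin{lemma}\label{approx}
There is $\varrho_0=M^{-C}\le\delta^p$ such that, for $|\lambda-\lambda^0|\le\varrho_0$ and $|J-J_0|\le J_0/2$, equation \eqref{lift} has a solution $(W,\sigma)(\lambda,J)$ with $W$ supported in $\hat\Omega$. It is holomorphic, real for real arguments, and $\|W\|_g\le10r$. Moreover:
\begin{enumerate}
\item $W-w^0$, $\sigma+\nu(w^0)$ and their $\lambda$-derivatives are $O(M^C\epsilon_1)$;
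\item $\partial_J\sigma$ converges uniformly to a nonzero constant as $M\to\infty$;
\item at $J=J_0$, we have $\|\hat L^{-1}\|\le M^C/J_0$, and the twist on $\hat\Omega$ is $\tw_\infty/(1-\tw_\infty)+o(1)$;
\item at $J=J_0$, we have $\|\pi_*W-w^0-\sqrt{J_0}e_{n_*}\|_{(s)}\le A/10$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: the equations with $m\ne0$.} Let $o$ be the site $v=0$, $m=1$, and let $\mathcal R$ consist of the other sites of $\hat\Omega$ with $m\ne0$. A site of $\mathcal R$ is \emph{slow} if $m=1$ and $\eta=0$, and \emph{fast} otherwise. For $|\sigma|\le\Theta$, we have $|\hat D|\ge\omega_0/2$ at slow sites and, by genericity, $|\hat D|\ge K^{1/2}$ at fast sites. This step works both for the weight $g$ and for the weight $0$.

Write $W=w+ae_o+Z$, where $w$ is supported in $\Omega_R$ with norm at most $4r$, $|a|\le r$, and $Z$ is supported in $\mathcal R$. Since $G(w)$ is supported in $\{m=0\}$, the equations on $\mathcal R$ determine $Z$ by contraction. Its slow part is $O(|a|/\omega_0)$ and its fast part is $O(|a|K^{-1/2})$, with constants depending only on $q$ and $\rho$.

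The equation at $o$ reads $\sigma=-G(W)_o/a$. Its right side is holomorphic and bounded by $2C_0$ on $|\sigma|\le\Theta$, so it has a unique fixed point.

Replacing $a$ by $-a$ amounts to shifting $\varphi$ by half a period. Hence $\sigma$, $\nu(W)$, $\mathcal G=1_{\Omega_R}G(W)$ and
\[
J:=\sum mW_{(v,m)}^2=a^2\bigl(1+O(\omega_0^{-2}+R/K)\bigr)
\]
are holomorphic in $a^2$. We use $J$, with $|J|\le r^2/2$, as a variable in place of $a^2$.

\emph{Step 2: averaging.} We claim that, for $\|w\|_g\le4r$,
\begin{equation}\label{aver}
(\sigma,\ \nu(W),\ \mathcal G)=(-2\bar\Psi_J,\ \bar\nu,\ 1_{\Omega_R}\nabla_w\bar\Psi)(w,J)+O(K^{-1/2}),
\end{equation}
with errors measured in $\ell^1$. By the maximum principle, we may assume $|J|=r^2/2$.

Up to $O(K^{-1/2})$ we have $W=w+\psi(\theta)e^{i\varphi}$, where $\|\psi/a-1\|\le\frac12$. For such a function, the binomial series shows that $\varphi$-averages depend on $\psi$ only through $\psi\check\psi$. It also shows that the part of $G$ with $m=1$ and $\eta=0$ is $\mathcal V\psi$, where $\mathcal V(\theta)$ is even and again depends on $\psi$ only through $\psi\check\psi$. The truncation to $\hat\Omega$ costs $O(e^{-g(R)})$. So the equations at $o$ and at the slow sites give
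\[
i\omega\psi'/\psi+\sigma+\mathcal V=O(K^{-1/2}).
\]
The odd part of this identity gives $(\log\psi\check\psi)'=O(K^{-1/2})$, hence $\psi\check\psi=J+O(K^{-1/2})$. Its mean gives $\sigma=-[\mathcal V]+O(K^{-1/2})$. Since $[\mathcal V]=2\bar\Psi_J$ when $\psi=\sqrt J$, the claim follows. By Cauchy's inequality, \eqref{aver} may be differentiated in $J$.

\emph{Step 3: the equations with $m=0$.} They read $Dw+\mathcal G=0$, where $\mathcal G=1_{\Omega_R}G(w)+O(J)$ in both norms. For $|J|\le M^{-C}$, a contraction gives a solution with $\|w-w^0\|_g\le M^C|J|$ plus a negligible term. This proves (1), with Cauchy's inequality for the derivatives.

In (iv), the site $o$ and the slow sites contribute $O(A/\omega_0)$. The fast sites contribute $O((RK)^s\sqrt{J_0}K^{-1/2})$, and $w-w^0$ contributes $O(R^sM^CJ_0)$. The last two terms tend to zero, so (iv) holds if $\omega_0$ is large.

\emph{Step 4: the linearization.} Return to the maps of Step 1. They satisfy $\hat DW+G(W)=Dw+\mathcal G$ on $\hat\Omega$, and $\langle mW,dW\rangle=\frac12dJ$. So, for variations $dW$ and $dW'$ induced by $(dw,dJ)$ and $(dw',dJ')$,
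\[
\langle\hat L\,dW,dW'\rangle=\langle D\,dw+d\mathcal G,dw'\rangle-\tfrac12\,d\sigma\,dJ'.
\]
The symmetry of $\hat L$ gives $\nabla_w\sigma=-2\mathcal G_J$. By \eqref{aver} and \eqref{Gam}, we have $\mathcal G_J=\frac12\beta+O(\epsilon_1)$ on $\Omega_R$ and $\sigma_J=-\frac12\Gamma_1+O(\epsilon_1)$.

Write a general vector as $dW+z$, with $dw=h$, $dJ=2x$, and $z$ supported in $\mathcal R$. This triangular change of variables has norm $O(J_0^{-1/2})$. In the variables $(h,x,z)$, up to $O(M^C\epsilon_1)$, the quadratic form of $\hat L$ and the linear form $d\nu$ become
\[
\begin{pmatrix}L^0_{\Omega_R}&\beta&0\\ \beta^T&\Gamma_1&0\\0&0&\hat L_{\mathcal R}\end{pmatrix}\qquad\text{and}\qquad(\beta,\Gamma_2,0).
\]
Here $\beta$ and $\Gamma_i$ are taken at $w^0$, and $\|\hat L_{\mathcal R}^{-1}\|\le1$. Let $\chi=\chi_{\Omega_R}(w^0)$. The Schur complement $\Gamma_1-\chi=(\Gamma_2-\Gamma_1)(\tw-1)$ has a nonzero limit, because $\tw_\infty\ne1$. This bounds $\hat L^{-1}$ and gives
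\[
\chi_{\hat\Omega}=\chi+\frac{(\Gamma_2-\chi)^2}{\Gamma_1-\chi}+o(1),
\]
which is (iii). Along the solution of Step 3 we have $\partial_Jw=-\frac12(L^0_{\Omega_R})^{-1}\beta+o(1)$. So the total derivative of $\sigma$ is $-\frac12(\Gamma_1-\chi)+o(1)$, which is (ii).
\end{proof}

Put $\tilde w=\pi_*W$. Its $g$-norm for the length $|\cdot|_*$ is at most $10r$. The map $\pi_*$ is an algebra homomorphism, and the nonzero elements of $\ker\pi$ have length at least $|k|/\sqrt d$. Therefore, whenever
\begin{equation}\label{close}
D_{n_*}(\lambda)=\sigma(\lambda,J),
\end{equation}
the residual $F(\lambda,\tilde w)$ is negligible. For the same reason, on $\pi(\hat\Omega)$ the linearization $L$ at $\tilde w$ and the vector $\beta(\tilde w)$ agree with $\hat L$ and $\beta(W)$ up to negligible errors.

\subsection{Inversion at fixed amplitude}
Let $\tilde M=K^{2s+4}$ and $\Omega=\Omega_{\tilde M^\tau}$.

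\begin{lemma}\label{inv}
There are $\ell_*=O(K^2)$ and a real $\lambda^\sharp$ within $\varrho_0/2$ of $\lambda^0$ such that \eqref{close} holds at $(\lambda^\sharp,J_0)$, and $\|L_\Omega^{-1}\|\le\exp(M^{2\vartheta})$ at this point.
\end{lemma}
\begin{proof}
\emph{Step 1: the hypersurface.} We choose a real $(\omega^\circ,c^\circ)$ within $\varrho_0/4$ of $\lambda^0$ at which
\begin{equation}\label{neigh}
\dist(2k\cdot\eta+|\eta|^2-c\cdot\eta,\ \omega\Z)\ge2\delta\qquad\text{for }0<|\eta|\le M^3.
\end{equation}
This is possible because $|k\cdot\eta|\ge K^{1/2}$, so each $\eta$ excludes a proportion $O(\delta)$ of the values of $\omega$.

Let $\ell_*$ be the integer nearest to $(|k|^2-c^\circ\cdot k)/\omega^\circ$, and let $\varrho=\varrho_0\delta^3$. For complex $|c-c^\circ|\le2\varrho$, equation \eqref{close} with $J=J_0$ reads $\omega=(|k|^2-c\cdot k-\sigma)/\ell_*$. By contraction it has a holomorphic solution $\omega(c)=\omega^\circ+O(\varrho/K)$. For real $c$, the bound \eqref{neigh} persists with $\delta$ in place of $2\delta$. On this hypersurface,
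\begin{equation}\label{zeta}
D_n=|\xi|^2-c\cdot\zeta(n)-\frac\ell{\ell_*}(|k|^2-\sigma),\qquad\zeta(n):=\xi-\frac\ell{\ell_*}k.
\end{equation}
The map $\zeta$ is linear, $\zeta(n_*)=0$, and $|\zeta(v)|\le C|v|$.

For real $c$, consider the $X$-blocks of $\Omega$ for $\mathsf d_*$. They have diameter at most $M$ and at most $M^{b+2}$ sites. A block is \emph{outer} if it is not contained in $\pi(\hat\Omega)$. All sites of an outer block satisfy $|n|\ge R/2$.

\emph{Step 2: counting small eigenvalues.} We show that, for an outer block $E$ defined with either threshold $\Theta$ or $2\Theta$,
\begin{equation}\label{count}
L_E\text{ has at most $M^\vartheta$ eigenvalues in }[-\delta^2,\delta^2].
\end{equation}
For a singular $n\in E$, the rectangle $Q_n=(n+[-2P,2P]^b)\cap\Omega$ lies in $E$. Call $n$ \emph{resonant} if some $h\ne0$, supported in $Q_n\cap(n+[-P,P]^b)$, satisfies $\|H_{Q_n}h\|_2\le\frac\delta4\|h\|_2$.

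Let $h\ne0$ lie in the spectral subspace of \eqref{count}. We have $\|L-L^0\|\le M^C\epsilon_1\le\delta^2$. Apply Lemma \ref{loc}(1) to $L^0_E$, with the distance $\mathsf d$ and with $P^{1/C_*}$ in place of $X$. We obtain a singular site $n$ and a nonzero restriction $h'=h_++h_-$ of $h$ such that
\[
\operatorname{supp}h_\pm\subset\pm(n+[-P,P]^b),\qquad\|L_E^0h'\|_2\le M^{2b+5}\delta^2\|h'\|_2.
\]
By \eqref{parab}, $D\ge R/4$ on the support of $h_-$. So $\|h_-\|_2\le C\|h'\|_2/R$. On $Q_n$, the last three terms of \eqref{struct} are negligible. Thus $h_+$ shows that $n$ is resonant.

It follows that $h$ cannot vanish on the union of the sets $\pm(n+[-P,P]^b)$ over resonant $n$. The cardinality of this union therefore bounds the number of eigenvalues.

By Lemma \ref{chains}(1), the singular sites of $E$ lie in $2(d+2)$ cubes of radius $M$. By \eqref{transl} and \eqref{mel}, two resonant sites in one cube are within $P^2$ of each other. So the union has $O(P^{2b})$ sites, which proves \eqref{count}. If no site is resonant, there is no eigenvalue in $[-\delta^2,\delta^2]$.

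\emph{Step 3: outer blocks with $|\zeta|<M^2$ at all singular sites.} Let $n$ be such a site and $x=\ell/\ell_*$. By \eqref{zeta},
\begin{equation}\label{quad}
(x^2-x)|k|^2+2xk\cdot\zeta+|\zeta|^2-c\cdot\zeta+x\sigma=O(1).
\end{equation}
If $|x|\le\frac12$, this gives $|n|\le CM^4$, which is impossible in an outer block. Otherwise it gives $|x-1|\le CM^2/K$, so $\xi=k+\eta$ with $|\eta|\le M^3$. Also $\eta\ne0$, because $n_*$ is the only singular site above $k$.

Suppose that $n$ is resonant, with vector $h$. Here $Q_n$ is a full cube. By genericity, $|D|\ge K^{1/2}$ on $Q_n$ away from the line $\Z\times\{\xi\}$. Hence $h$ lives on that line up to $O(K^{-1/2})$. Outside $Q_n$, the vector $Hh$ is $O(e^{-g(P)})\|h\|$. So the restriction of $H$ to the whole line has spectrum in $[-\delta/2,\delta/2]$.

This restriction is the operator $i\omega\partial_\theta+|\xi|^2-c\cdot\xi+\int V\,dy$ on the circle. Its eigenvalues are
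\[
D_{(\ell',\xi)}+\nu(w^0)=D_{(\ell',\xi)}-D_{n_*}+O(M^C\epsilon_1),\qquad\ell'\in\Z,
\]
where we used Lemma \ref{approx}(1). This contradicts \eqref{neigh}. Thus $\|L_E^{-1}\|_2\le\delta^{-2}$ for these blocks.

\emph{Step 4: the other outer blocks.} Fix $n_0\in\Omega$ with $|\zeta_0|\ge M^2$, where $\zeta_0=\zeta(n_0)$. Suppose that $n_0$ is a singular site of an outer block for some real $c'$ with $|c'-c^\circ|\le\varrho$. Let $E$ be the block of $n_0$ at $c'$ for the threshold $2\Theta$. We vary the speed along
\[
c(t)=c'+t\zeta_0/|\zeta_0|^2,\qquad|t|\le12\varrho.
\]

Each site of $E$ has the form $\pm(n_0+\pi(v,m))$ with $|(v,m)|\le M$. There $\zeta=\pm\zeta_0+O(M)$, so the sign is well defined. Let $\mathcal J$ be the diagonal matrix of these signs. By \eqref{quad} at $n_0$, we have $|\ell/\ell_*|\le C(M+|\zeta_0|/K)$ on $E$. The $c$-derivatives of $\sigma$ and $\tilde w$ are bounded, by Lemma \ref{approx}(1) and \eqref{incr}. So \eqref{zeta} gives
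\begin{equation}\label{pencil}
L_E(t)=L_E(0)-t\mathcal J+O(\varrho/M).
\end{equation}
In the same way, $D_n$ changes by $O(\varrho)$ at all sites with $\mathsf d_*(n,n_0)\le M$. Hence, for real $t$, the block of $n_0$ at $c(t)$ for the threshold $\Theta$ is contained in $E$ whenever it exists.

Since $\mathcal J$ is indefinite, the eigenvalues need not be monotone in $t$. We use an imaginary value of $t$ instead. Split $E$ into pieces $E^m$ according to $m$. Their mutual $\mathsf d$-distances are at least $M$, so $L^0_E(0)$ is a direct sum over these pieces up to a negligible error. By \eqref{parab}, $\mathcal J$ is constant on the singular sites of each piece.

Let $h$ be a complex unit vector on $E^m$ with $\|(L^0_{E^m}(0)-i\varrho\mathcal J)h\|_2\le1$. Then \eqref{conc} gives
\[
|\operatorname{Im}\langle(L^0_{E^m}(0)-i\varrho\mathcal J)h,\bar h\rangle|=\varrho|\langle\mathcal Jh,\bar h\rangle|\ge\tfrac45\varrho.
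\]
Together with \eqref{pencil} and $\|L-L^0\|\le M^C\epsilon_1$, this yields $\|L_E(i\varrho)^{-1}\|_2\le2/\varrho$.

By \eqref{count}, Lemma \ref{cartan} applies with $\delta^2$ in place of $\delta$, $\mathsf n=M^\vartheta$, and $\eps=(M\#\Omega)^{-1}$. We get
\begin{equation}\label{far}
\|L_E(t)^{-1}\|_2\le\exp(CM^\vartheta\log^2M)
\end{equation}
on $[-\varrho,\varrho]$, outside a set of measure $\eps\varrho$.

Cut each line parallel to $\zeta_0$ into intervals of $t$-length $\varrho$. Apply the above in each interval that contains a point $c'$ of the kind considered. By Fubini's theorem, $n_0$ excludes a proportion $O(\eps)$ of the real ball $|c-c^\circ|\le\varrho$. Summing over $n_0$, we find a speed $c$ which is never excluded. We let $\lambda^\sharp=(\omega(c),c)$.

\emph{Step 5: conclusion.} At $\lambda^\sharp$, every vector $h$ supported in a single block satisfies
\[
\|L_\Omega h\|\ge\exp(-CM^\vartheta\log^2M)\|h\|.
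\]
For outer blocks this follows from Step 3 and \eqref{far}. For the others it follows from Lemma \ref{approx}(3). Lemma \ref{loc}(1), for $\mathsf d_*$, completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{add}]
By Lemma \ref{approx}(2), equation \eqref{close} has a holomorphic solution $J(\lambda)=J_0(1+O(1/K))$ for $|\lambda-\lambda^\sharp|\le J_0K^{-3}$. Set $\tilde w(\lambda)=\pi_*W(\lambda,J(\lambda))$. It is supported in $\Omega_{\tilde M}$, and $\|\tilde w\|\le r-\delta+M^C\epsilon_1\le r-1/\tilde M$. Cauchy's inequality gives $\|\partial_\lambda\tilde w\|\le\tilde M$ on the ball of half the radius.

So, by Lemma \ref{inv}, $\tilde w$ is an $(\tilde M,N,\eps)$-family with centre $\lambda^\sharp$, where $N=\exp(M^{2\vartheta})$ and $\eps=\exp(-M^{4\vartheta})$. By Lemma \ref{loc}(3) for $|\cdot|_*$ and Lemma \ref{approx}(3), its twist tends to $\tw_\infty/(1-\tw_\infty)$. This number is not in the closed set $\mathcal Z$.

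We apply Lemma \ref{step} with $M'=N$ and iterate. By \eqref{limit}, the limit $(\lambda',w')$ is regular for large $M$, and
\[
\|w'-\tilde w(\lambda^\sharp)\|_{(s)}\le1/\tilde M+C\tilde M^{s+1}/N\longrightarrow0.
\]
The proposition now follows from Lemma \ref{approx}(1), (4) and from $\|w^0-w_\infty\|_{(s)}\to0$.
\end{proof}

\section{The statistical ensemble and the measure}\label{ensemble}
We apply Proposition \ref{add} along a tree, then average over the symmetries and over the mass.

\subsection{A Cantor set of solutions at fixed mass}
Let $\mathcal T=\prod_{j\ge1}\{1,\dots,2^j\}$, with the product $\mathbb P$ of the uniform measures. Let $(\lambda_\emptyset,w_\emptyset)$ be given by Proposition \ref{start}, and fix $A\ge\max(3A_0,8\rho+8\|w_\emptyset\|_{(s)})$.

List the nonempty finite words $\ba$ by increasing length. To a word $\ba$ of length $j$ we attach a regular solution $(\lambda_\ba,w_\ba)$ and a site $n_\ba=(\ell_\ba,k_\ba)$. They are obtained by applying Proposition \ref{add} to the parent of $\ba$, with amplitude $2^{-j}A$ and with direction $\mathbf e_j$, the coordinate vector of index $j$ modulo $d$. Let $\Delta_\ba$ be the increment of $w$. We require that $\lambda$ moves by at most $2^{-j}$, and that
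\begin{equation}\label{freq}
|k_\ba|\ge2^{j^2},\qquad\bigl|k_\ba/|k_\ba|-\mathbf e_j\bigr|\le1/j.
\end{equation}

Put $\mathsf N_k(w)=\langle k\rangle^s\sum_\ell|w_{(\ell,k)}|$. For fixed $w$ with $\|w\|_{(s)}<\infty$, it tends to zero as $k\to\infty$. For fixed $k$, it tends to zero with $\|w\|$. At each word we can take $k_\ba$ as large, and $\|\Delta_\ba\|$ as small, as we please. So we can also arrange that, for every $\ba$ of length $j$,
\[
\mathsf N_{k_\ba}(w_\emptyset)+\sum_{\ba'\ne\ba}\mathsf N_{k_\ba}(\Delta_{\ba'})\le2^{-j}A/8.
\]

We have $\|\Delta_\ba\|_{(s)}\le\frac982^{-j}A$. Hence the solutions converge along each $z\in\mathcal T$, uniformly in $z$, and the limits solve \eqref{red} coefficient by coefficient. We obtain a continuous map $z\mapsto(\kappa,\lambda,U)$ into the solutions of \eqref{full}, with $\omega\ge1$ and
\begin{equation}\label{size}
\|U\|_2=\rho,\qquad\|U\|_{(s)}\le\tfrac54A.
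\end{equation}
Moreover, for every $\theta$ and every word $\ba$ of length $j$, the function $u=U(\theta,\cdot)$ satisfies
\begin{equation}\label{coef}
\langle k_\ba\rangle^s|\hat u(k_\ba)|\ \begin{cases}\ge\frac342^{-j}A&\text{if $z$ begins with $\ba$},\\[2pt] \le\frac182^{-j}A&\text{otherwise}.\end{cases}
\end{equation}

\subsection{Construction of the statistical ensemble}
The objects $\rho$, $A\ge3A_0$, $(k_\ba)$ and the continuous map $z\mapsto(\kappa,\lambda,U)$ range over a Polish space, with $U$ measured in $\|\cdot\|_{(s)}$. The conditions $\omega\ge1$, \eqref{full} and \eqref{freq}--\eqref{coef} define a closed subset of it. We have just shown that this subset projects onto all $\rho>0$.

By the Jankov--von Neumann theorem \cite[18.1]{Kec}, the projection has a universally measurable section. By Lusin's theorem, this section is continuous on each of countably many compact sets whose union $\mathcal B$ satisfies $\mathfrak m(\mathcal B)=1$. Define
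\[
\Phi:\mathcal B\times\mathcal T\times\T^{d+2}\to H^s,\qquad\Phi(\rho,z,\varphi,\theta,y)=e^{i\varphi}U_{\rho,z}(\theta,\cdot+y).
\]
Let $\Sigma$ be the range of $\Phi$, and let $\mu$ be the image of $\mathfrak m\otimes\mathbb P\otimes\mathrm{Haar}$. Then $\Sigma$ is $\sigma$-compact and $\mu(\Sigma)=1$.

\subsection{Properties of $\Sigma$ and $\mu$}\label{further}
\begin{proof}[Proof of Theorem \ref{main}]
On any $\mathcal M$, two solutions with the same datum in the class of (1) satisfy
\[
\|u(t)-v(t)\|_{L^2}\le C\Bigl|\int_0^t\bigl(\|u\|_{L^\infty}^{2q}+\|v\|_{L^\infty}^{2q}\bigr)\|u-v\|_{L^2}\,dt'\Bigr|.
\]
They coincide by Gronwall's lemma. With Remark \ref{const}, this settles the case of a general manifold. Now let $\mathcal M=\T^d$.

\emph{Items (1), (3), (4).} By \eqref{ansatz} and uniqueness,
\[
\phi^t\Phi(\rho,z,\varphi,\theta,y)=\Phi(\rho,z,\varphi-\kappa t,\theta-\omega t,y-ct).
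\]
This solution is bounded and continuous in $H^s$. The formula shows that $\phi^t$ is continuous on each of the compact pieces of $\Sigma$, and that $\phi^t\Sigma=\Sigma$. It preserves $\mu$ because translations preserve the Haar measure.

\emph{Items (2), (8).} By \eqref{size}, and \eqref{coef} with $j=1$, every point of an orbit satisfies $\frac38A\le\|u\|_{H^s}\le\frac54A$.

\emph{Item (5).} Bounded solutions conserve mass, and $\omega\ne0$. So $\|U(\theta,\cdot)\|_{L^2}$ does not depend on $\theta$. By \eqref{size}, it equals $\rho$.

\emph{Item (6).} Given $e\ne0$, consider the infinitely many $j$ with $e\cdot\mathbf e_j\ne0$. Let $\ba$ consist of the first $j$ letters of $z$. For large such $j$, \eqref{freq} and \eqref{coef} give
\[
|e\cdot k_\ba|^{s'}|\hat u(k_\ba)|\ge C^{-1}2^{j^2(s'-s)-j}\longrightarrow\infty.
\]

\emph{Item (7).} Write $\mu=\int\mu_\rho\,d\mathfrak m(\rho)$, where $\mu_\rho$ is the image measure at fixed $\rho$. By \eqref{coef}, two data with the same $\rho$ whose words differ among the first $j$ letters are at $H^s$ distance at least $\frac582^{-j}A$. So a Borel set of diameter at most $2^{-j-1}A$ has $\mu_\rho$-measure at most $2^{-j(j+1)/2}$.

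It follows that $\mu_\rho(E)\le C_{\rho,N}(\operatorname{diam}E)^N$ for every $N$ and every Borel set $E$. Hence $\mu_\rho$ vanishes on Borel sets of Hausdorff dimension less than $N$, for every $N$. Integrating in $\rho$ completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, Infinite dimensional invariant tori for nonlinear Schr\"odinger equations, preprint, 2024.
\bibitem{BP} J. Bernier, M. Procesi, Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations, arXiv:2610.26044.
\bibitem{BB} M. Berti, P. Bolle, Quasi-periodic solutions with Sobolev regularity of NLS on $\T^d$ with a multiplicative potential, \emph{J. Eur. Math. Soc.} 15 (2013).
\bibitem{BM} M. Berti, A. Maspero, Long time dynamics of Schr\"odinger and wave equations on flat tori, \emph{J. Differential Equations} 267 (2019); arXiv:1811.06714.
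\bibitem{BMP} L. Biasco, J. E. Massetti, M. Procesi, Small amplitude weak almost periodic solutions for the 1-d NLS, \emph{Duke Math. J.} 172 (2023).
\bibitem{B94} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, \emph{Comm. Math. Phys.} 166 (1994).
\bibitem{B98} J. Bourgain, Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schr\"odinger equations, \emph{Ann. of Math.} 148 (1998).
\bibitem{B05} J. Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Princeton University Press, 2005.
\bibitem{BD} J. Bourgain, C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, \emph{Amer. J. Math.} 126 (2004).
\bibitem{CW} W. Craig, C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993).
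\bibitem{EK} L. H. Eliasson, S. B. Kuksin, KAM for the nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 172 (2010).
\bibitem{GLS} S. Gueye, F. G. Longmou-Moffo, M. Sy, Probabilistic global-wellposedness for the energy-supercritical Schr\"odinger equations on compact manifolds, arXiv:2502.08812.
\bibitem{Kec} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{KS} S. Kuksin, A. Shirikyan, Randomly forced CGL equation: stationary measures and the inviscid limit, \emph{J. Phys. A} 37 (2004).
\bibitem{Lev} B. Ya. Levin, \emph{Lectures on entire functions}, American Mathematical Society, 1996.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, \emph{Invent. Math.} 227 (2022).
\bibitem{OAI} OpenAI, Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus, preprint, github.com/openai/math, 2026.
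\bibitem{Pos} J. P\"oschel, On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation, \emph{Ergodic Theory Dynam. Systems} 22 (2002).
\bibitem{PP} C. Procesi, M. Procesi, A KAM algorithm for the resonant non-linear Schr\"odinger equation, \emph{Adv. Math.} 272 (2015).
\bibitem{Sy} M. Sy, Almost sure global well-posedness for the energy supercritical Schr\"odinger equations, \emph{J. Math. Pures Appl.} 154 (2021).
\bibitem{Sy26} M. Sy, Regularity and pathwise bounds for probabilistic solutions of PDEs, arXiv:2602.16478.
\bibitem{SY} M. Sy, X. Yu, Almost sure global well-posedness for the energy supercritical NLS on the unit ball of $\R^3$, arXiv:2007.00766.
\bibitem{Wang} W.-M. Wang, Energy supercritical nonlinear Schr\"odinger equations: quasiperiodic solutions, \emph{Duke Math. J.} 165 (2016).
\end{thebibliography}
\end{document}
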